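\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{quest}[prop]{Question}

\def\co{\colon\thinspace}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tom}{\widetilde{\omega}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Minimal odd-symplectic forms]{Minimal odd-symplectic forms
on three-manifolds with Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


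\begin{abstract}
We show that every closed, oriented $3$-manifold that carries a transitive
Anosov flow with orientable foliations also carries a smooth odd-symplectic
form all of whose characteristics are dense, and hence a smooth minimal
volume-preserving flow. In particular, infinitely many hyperbolic
$3$-manifolds are minimal energy levels in closed symplectic $4$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}
A flow is called \emph{minimal} if each of its orbits is dense.
M.~Herman~\cite{herm98} asked whether the Hamiltonian flow on a compact
energy level in $\R^{2n}$ can have this property, and J.~Fish and
H.~Hofer~\cite{fiho23} proved that in $\R^4$ it cannot. Their proof depends
on the ambient space. H.~Geiges and K.~Zehmisch~\cite{geze17} showed that the
symplectic cobordism which should replace this space for an abstract energy
level need not exist. They also drew attention to the scarcity
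of known minimal flows in dimension three.

Abstract energy levels are described as follows. An \emph{odd-symplectic form}
on a closed, connected, oriented $3$-manifold $M$ is a closed $2$-form $\omega$
without zeros. Its \emph{characteristics} are the leaves of the line field
$\ker\omega$, and we call $\omega$ \emph{minimal} if all of them are dense.
Given a volume form $\mathrm{vol}$, the equation $i_X\mathrm{vol}=\omega$
identifies odd-symplectic forms with non-singular volume-preserving vector
fields~$X$. Forms and vector fields are of class $C^{\infty}$ throughout.

\begin{quest}
\label{quest:main}
Which closed $3$-manifolds carry a minimal odd-symplectic form?
\end{quest}

The classical examples are the homogeneous ones: linear flows on~$T^3$,
nilflows, and horocycle flows. The underlying manifolds are Seifert fibred,
and to our knowledge no other manifold was known to carry such a form.
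Our main result is that there are many more.

\begin{thm}
\label{thm:main}
Let $M$ be a closed, connected, oriented $3$-manifold that admits a transitive
Anosov flow with orientable weak stable and unstable foliations.
Then $M$ carries an exact minimal odd-symplectic form. In particular,
every volume form on $M$ is preserved by a smooth minimal flow.
\end{thm}

\begin{cor}
\label{cor:level}
Every such $M$ is a regular level of a smooth Hamiltonian on a closed
symplectic $4$-manifold, with minimal Hamiltonian flow on this level.
\end{cor}

This applies to all torus bundles over the circle whose monodromy has trace
greater than~$2$. It also applies to the $n$-surgery on the figure-eight knot
for every $n\in\Z$, see~\cite{good83}; this manifold is hyperbolic for
$|n|\geq 5$ by~\cite{thur79}. The orientability of the foliations can always be
achieved in a double cover, so the many fibred hyperbolic manifolds
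with Anosov flows found in~\cite{bbmy26} yield further examples.
We prove no converse to Theorem~\ref{thm:main}. In particular, we do not
address Gottschalk's conjecture on minimal flows on~$S^3$.

An earlier link between Anosov flows and minimality is Plante's
theorem~\cite{plan72}: the strong stable foliation of a transitive Anosov
flow is minimal, unless the flow is a suspension with constant return time.
For contact Anosov flows, which exist on certain hyperbolic
manifolds~\cite{foha13}, this foliation is of class~$C^1$. In general it is not
smooth, and minimality does not survive an arbitrary smoothing. The point of
Theorem~\ref{thm:main} is to have smoothness and an invariant volume form
together with minimality.

Several ingredients of the proof come from elsewhere. Our plug is a variant of
Wilson's mirror-symmetric plug~\cite{wils66}, in the twisted, volume-preserving
form due to G.~Kuperberg~\cite{kupe96}. The concluding Baire category argument
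is in the manner of Fathi and Herman~\cite{fahe77}.
Berger, Gourmelon and Helfter~\cite{bgh22} realised prescribed maps as
renormalisations of small perturbations, in the non-conservative setting, and
Berger and Turaev~\cite{betu22} approximated Hamiltonian maps by shears.
Closest to our Section~\ref{section:small} is the recent smooth counterexample
to the Hamiltonian Seifert conjecture in $\R^4$ by Gonz\'alez-Prieto, Miranda,
Peralta-Salas and Ramos~\cite{gmpr26}. They lengthen periodic orbits by
reproducing a given area-preserving map on a thin band, using a slow region, an
approximation by shears to high order, and a final small correction.
Proposition~\ref{prop:small} is a version of that device for our plug; we prove
it in full. The main new point is the self-similarity established in
Lemma~\ref{lem:scaling} and Proposition~\ref{prop:absorb}.

\section{Idea of the construction}
By a theorem of Fried, $M$ is a Dehn filling of the mapping torus $N$ of a
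pseudo-Anosov map of a punctured translation surface. The vertical lines in the
fibres of $N$ are the characteristics of an odd-symplectic form, and the
suspension flow rescales this form.
In Section~\ref{section:surgery} we close up $N$ by cutting it along certain
transverse annuli and regluing with an area-preserving map~$g$. The suspension
flow shows that the resulting odd-symplectic manifold $M_g$ does not change,
up to a constant factor, when $g$ is replaced by a small copy~$g^{\delta}$.

In Section~\ref{section:plug} we define a particular odd-symplectic form
$\omega_*$ on $M$ by placing a plug in each of the filling tori. The closure of
every characteristic of $\omega_*$ contains one of the closed characteristics
inside the plugs. This form has two further properties.
First, $(M,\omega_*)$ is itself of the form $M_g$
(Section~\ref{section:absorb}). Secondly, for small $\delta$ one can turn
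$(M,\omega_*)$ into $M_{g^{\delta}}$ by a $C^{\infty}$-small perturbation
inside the plugs (Section~\ref{section:small}).

Hence $\omega_*$ is a limit of rescaled copies of itself. In these copies the
closed characteristics have become very long, and they pass through a
prescribed open set. So do all other characteristics, since they accumulate on
the closed ones. In Section~\ref{section:proof} we conclude that a generic limit
of copies of $\omega_*$ is minimal. Corollary~\ref{cor:level} is proved in
Section~\ref{section:levels}.

\section{Surgical description of the manifolds}
\label{section:surgery}
Let $S$ be a closed, connected translation surface, and $P\subset S$ a
non-empty finite set containing the cone points. We write $(u,v)$ for the flat
coordinates on $S\setminus P$. Let $f$ be a homeomorphism of the pair $(S,P)$
that is affine with derivative $\mathrm{diag}(\lambda,\lambda^{-1})$,
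where $\lambda>1$. We use the following standard properties of pseudo-Anosov
and linear Anosov maps, see~\cite{flp79}.
\begin{itemize}
\item[(D1)] No horizontal or vertical segment joins two points of~$P$. Every
horizontal or vertical ray that does not end in $P$ is dense in~$S$.
\item[(D2)] Given a non-empty open subset of $S$, every sufficiently long
vertical segment in $S\setminus P$ meets it.
\end{itemize}
On the mapping torus
\[ N:=\bigl((S\setminus P)\times\R\bigr)/(\,\cdot\,,t+\log\lambda)\sim
(f(\,\cdot\,),t)\]
we have the forms
\[ \alpha:=\rme^t\,\rmd u,\qquad
\omega_N:=\rmd\alpha=\rme^t\,\rmd t\wedge\rmd u.\]
The characteristics of $\omega_N$ are the vertical lines in the fibres of
$t\co N\rightarrow\R/(\log\lambda)\Z$. We orient them by $\partial_v$ and
measure their length with the $1$-form $\rme^{-t}\,\rmd v$. The suspension
flow $Y^s$, given by $t\mapsto t+s$, satisfies $(Y^s)^*\omega_N=\rme^s\omega_N$,
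and it multiplies vertical lengths by~$\rme^{-s}$.

A \emph{prong} is a horizontal or vertical ray that starts in~$P$. There are
four kinds of prongs, pointing right, up, left and down.
The ends of $N$ correspond to the $f$-orbits in~$P$.

\begin{defn}
We call $N$ \emph{two-pronged} if, at each $f$-orbit in $P$, the map $f$
permutes the prongs of each kind transitively. These prongs then sweep out four
cylinders at the corresponding end of~$N$, whose core curves define the
\emph{longitude} of that end. A Dehn filling of all ends of $N$ is
\emph{integral} if each meridian intersects the longitude exactly once.
\end{defn}

\begin{thm}[Fried]
\label{thm:Fried}
Every manifold $M$ as in Theorem~\ref{thm:main} is an integral filling of a
two-pronged mapping torus~$N$.
\end{thm}

Indeed, by \cite{frie83} a transitive Anosov flow is, in the complement of a
finite non-empty set of closed orbits, topologically equivalent to the
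suspension of a pseudo-Anosov (or linear Anosov) map of a punctured surface.
The weak foliations correspond to the suspended invariant foliations.
If the former are orientable, the flat structure is a translation structure,
and the map has positive eigenvalues. Moreover, each of the removed orbits then
has two stable and two unstable half-leaves, and its meridian crosses each of
them once.

From now on, $M$ is any integral filling of a two-pronged~$N$.

\subsection{Coordinates at the ends}
Consider an end with $n$ prongs of each kind, and set $\ell:=n\log\lambda$.
Take flat coordinates $(u,v)$, $v\geq 0$, centred at a point of $P$, on the
sector of angle $\pi$ around an upward prong. In these coordinates $f^n$ is
linear. Therefore
\[ t\in\R/\ell\Z,\qquad x:=\rme^tu,\qquad w:=\rme^{-t}v\]
are coordinates on one half of a neighbourhood of the end, with
\[ \alpha=\rmd x-x\,\rmd t,\qquad \omega_N=\rmd t\wedge\rmd x,\qquad
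\rme^{-t}\,\rmd v=\rmd w+w\,\rmd t.\]
A downward prong gives such coordinates on the other half. After multiplying
the flat metric by a large constant, we may assume that the sets
\[ Q^{\pm}:=\bigl\{(t,x,w)\co |x|\leq 2,\ 0\leq\pm w\leq 1\bigr\},\]
less the circle $\{x=w=0\}$, are embedded in $N$, that they meet only along
$\{w=0\}$, and that those of different ends are disjoint. From here on
$Q^{\pm}$ stands for the union over all ends. Likewise, we write $\A$ for the
disjoint union of the cylinders $\R/\ell\Z\times\R$, with area form
$\rmd t\wedge\rmd x$. All constants and functions may depend on the end.

For a function $p$ of one variable we define the \emph{twist}
\[ D_p(t,x):=(t+p(x),x).\]
In $N$, the face $\{w=0\}$ of $Q^-$ is attached to that of $Q^+$ by
$D_{\sigma}$, where $\sigma$ takes a constant value $\sigma_{\pm}$ on
$\{\pm x>0\}$. The real numbers $\sigma_{\pm}$ are determined modulo~$\ell$.

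Let $\LL\subset N$ be the union of the cylinders swept out by the horizontal
prongs. These cylinders are leaves of the foliation $\ker\rmd v$, and they are
dense by~(D1). The coordinates $(t,x)$ on the face of $Q^-$ extend to an
area-preserving parametrisation of $\LL$ by $\A\setminus\{x=0\}$ in which
$Y^s(t,x)=(t+s,\rme^sx)$. We use it for the lower side of~$\LL$, where the
characteristics arrive. For the upper side we use the parametrisation coming
from~$Q^+$. The two differ by~$D_{\sigma}$.

\subsection{Regluing}
A \emph{gluing map} is an area-preserving diffeomorphism $g$ of $\A$ that
equals $D_{\sigma}$ outside a compact subset of some $\{|x|<R\}$. Cut $N$
along the part $\{0<|x|\leq R\}$ of $\LL$, add the circles $\{x=0\}$ to both
sides of the cut, and attach the lower side to the upper side by~$g$.
With the smooth structure defined by vertical collars, this gives a closed
manifold $M_g$, independent of~$R$. The form $\omega_N$ induces an
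odd-symplectic form $\omega_g$ on it. By an \emph{isomorphism} of odd-symplectic
manifolds we mean a diffeomorphism that preserves the forms.

For any map $g$ of $\A$ and $\delta>0$ we set
\[ g^{\delta}:=s_{\delta}\circ g\circ s_{\delta}^{-1},\qquad
s_{\delta}(t,x):=(t,\delta x).\]

\begin{lem}
\label{lem:scaling}
Let $T>0$ be a common multiple of the numbers $\ell$, and $\delta=\rme^{-T}$.
For every gluing map~$g$, the map $Y^{-T}$ induces an isomorphism
$(M_g,\delta\omega_g)\rightarrow(M_{g^{\delta}},\omega_{g^{\delta}})$.
It preserves the fibres of $N$ and multiplies vertical lengths by~$1/\delta$.
\end{lem}

\begin{proof}
On either side of $\LL$, the map $Y^{-T}$ acts as $s_{\delta}$.
\end{proof}

Choose a smooth function $\tau$ with
\begin{equation}
\label{eqn:tau}
\tau=0\ \text{ for }|x|\leq\tfrac12,\qquad
\tau=\sigma\ \text{ for }|x|\geq\tfrac34,\qquad
\int_{\R}(\sigma-\tau)\,\rmd x=0.
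\end{equation}
Then $Q:=Q^-\cup_{D_{\tau}}Q^+$ is a union of solid tori. A meridional disc is
given by $\{t=0\}$ in $Q^-$ together with $\{t=\tau(x)\}$ in~$Q^+$.
So $M_{D_{\tau}}$ is an integral filling of~$N$. Adding $\ell$ to
$\sigma_+$ changes the meridian by a longitude. Hence we can, and do, choose
the numbers $\sigma_{\pm}$ such that $M=M_{D_{\tau}}$.

\section{The plug}
\label{section:plug}
We describe the plug with the help of a height coordinate $z\in[-6,6]$, whose
relation to $w$ will be fixed in a moment. Choose smooth functions as follows.
\begin{itemize}
\item[(i)] $\varphi(x)$ is odd and vanishes to infinite order at~$0$. It
satisfies $\varphi'(x)>0$ for $x\neq 0$ and $|\varphi(x)|\leq|x|$, with
$\varphi(x)=x$ for $|x|\geq\frac14$.
\item[(ii)] $\zeta(z)\in[0,1]$ is even, supported in $\{1<|z|<4\}$, and equal
to $1$ precisely for $2\leq|z|\leq 3$.
\item[(iii)] $b_0(x)$ is supported in $(-1,1)$, equals $1$ for
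$|x|\leq\frac12$, and has integral~$0$.
\item[(iv)] $\beta(z)$ is supported in $(\frac52,3)$ and has integral~$1$.
\end{itemize}
Set
\begin{eqnarray*}
H(x,z) & := & (1-\zeta(z))\,x+\zeta(z)\,\varphi(x),\\
b(x,z) & := & \sign(z)\,\zeta(z)\,b_0(x),\\
B(x,z) & := & b(x,z)+\beta(z)\,(\sigma-\tau)(x)\,\varphi'(x).
\end{eqnarray*}
The function $B$ is smooth, since $\varphi'$ is flat at the jump of~$\sigma$.
As $\varphi$ preserves the intervals $[-\frac14,0]$ and $[0,\frac14]$, we have
$(\sigma-\tau)\circ\varphi=\sigma-\tau$. With (\ref{eqn:tau}) this gives
\begin{equation}
\label{eqn:flux}
\int_{\R}B(x,z)\,\rmd x=0\quad\text{for all }z.
\end{equation}
The derivative $H_x$ is positive, except on
\[ \Gamma:=\{x=0,\ 2\leq|z|\leq 3\},\]
where $H_x=0$ and $B=\sign(z)$. So there is a constant $\Lambda>\ell$ with
$\Lambda H_x+\sign(z)B>0$ for $1\leq|z|\leq 4$. Define $z$ on $Q$ by
$w=w(z)$, where $w\co[-6,6]\rightarrow[-1,1]$ is an odd diffeomorphism with
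$w(z)=\rme^{\Lambda(z-5)}$ on $[1,4]$.

We now define $\omega_*$ on $M$ to be $\omega_N$ outside $Q$, and
\[ \omega_*:=\rmd t\wedge\rmd H+B\,\rmd x\wedge\rmd z\quad\text{on }Q^{\pm}.\]
This equals $\rmd t\wedge\rmd x$ near $\partial Q^{\pm}$. It is odd-symplectic,
with kernel spanned by
\[ Z:=B\,\partial_t-H_z\,\partial_x+H_x\,\partial_z.\]
Our choice of $\Lambda$ ensures that
\begin{equation}
\label{eqn:transverse}
(\rmd w+w\,\rmd t)(Z)=w'H_x+wB>0.
\end{equation}
The $t$-circles in $\Gamma$ are closed characteristics. We call them the
\emph{core circles}.

\begin{lem}
\label{lem:core}
The form $\omega_*$ is exact, and the closure of each of its characteristics
contains a core circle.
\end{lem}

\begin{proof}
Outside $Q$ we have $\omega_*=\rmd\alpha$. For exactness it suffices that
$\int_{\Delta}\omega_*=\int_{\partial\Delta}\alpha$ for the meridional
discs $\Delta$ described above. On $Q^{\pm}$ we have
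$\omega_*=\rmd(\rmd x-H\,\rmd t)+B\,\rmd x\wedge\rmd z$. By (\ref{eqn:flux})
and Stokes's theorem on the two halves of~$\Delta$, the two integrals differ by
$\pm\int x\tau'\,\rmd x=\pm\int(\sigma-\tau)\,\rmd x=0$.

The vector field $Z$ is tangent to $\{x=0\}\subset Q$, and there its
$z$-component is positive except on~$\Gamma$. So the closure of a
characteristic through a point of $\{x=0\}$ contains a core circle. It remains
to show that the closure of every characteristic meets $\{x=0\}$.

The function $H$ is constant along characteristics, and $\{H=0\}=\{x=0\}$.
A characteristic with $H=h\neq 0$ runs from the bottom of $Q$ to the top.
Including the contribution of the gluing map, its $t$-coordinate changes by
\[ \tau(h)+\int_{\{H=h\}}\frac{B}{H_x}\,\rmd z
=\tau(h)+(\sigma-\tau)(h)=\sigma(h),\]
since $b/H_x$ is odd in~$z$. Thus it leaves $Q$ at the same point as the
vertical line in $N$ with the same entry point. A characteristic that misses
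$\{x=0\}$ therefore coincides outside $Q$ with a complete vertical line.
By~(D1) this line is dense in its fibre, so it accumulates on the circles
$\{x=0,\ z=-6\}$.
\end{proof}

\section{Absorbing the plug in the gluing map}
\label{section:absorb}

\begin{prop}
\label{prop:absorb}
Let $I\subset\R/(\log\lambda)\Z$ be a non-empty open interval. There are a
gluing map $g=D_{\tau}\circ k$, with $k$ generated by a compactly supported
time-dependent Hamiltonian on~$\A$, a constant $c>0$, and an isomorphism
$(M,\omega_*)\rightarrow(M_g,\omega_g)$ under which the image of every core
circle contains a vertical segment of length at least $c$ in a fibre over~$I$.
\end{prop}

\begin{proof}
Consider one component of $Q^+$. Extend $\omega_*$ by $\rmd t\wedge\rmd x$ to
\[ E:=\R/\ell\Z\times\R\times(0,\infty)\ni(t,x,w),\]
and set $\theta:=t+\log w\in\R/\ell\Z$. By (\ref{eqn:transverse}) we may
rescale $Z$ such that $\rmd\theta(Z)=1$. Then $Z$ equals $X:=w\,\partial_w$,
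and $\omega_*$ equals $\rmd t\wedge\rmd x$, outside a compact subset of
\[ E_0:=\{|x|<1,\ \rme^{-4\Lambda}<w<\rme^{-\Lambda}\}.\]
Each level set $\Sigma$ of $\theta$ is a plane with coordinates $(x,w)$, and
$\Sigma\cap Q^+$ lies in a single leaf of $\ker\rmd v$. Since $\LL$ is dense,
we can choose the level such that $\Sigma\cap Q^+\subset\LL$.
The plane $\Sigma$ is a global cross-section for the flows $Z^s$ and $X^s$,
with return time~$\ell$.

Both $\omega_*$ and $\rmd t\wedge\rmd x$ restrict to area forms on~$\Sigma$.
Their difference
\[ \rmd\bigl((x-H)\,\rmd t\bigr)+B\,\rmd x\wedge\rmd z\]
has integral zero by~(\ref{eqn:flux}). Moser's theorem yields a diffeomorphism
$j$ of~$\Sigma$, compactly supported in the rectangle $\Sigma\cap E_0$, with
$j^*(\rmd t\wedge\rmd x)=\omega_*$ on~$\Sigma$. The core circles meet $\Sigma$
in the arc $\Gamma\cap\Sigma$. Hamiltonian isotopies of a rectangle can shrink
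an arc along itself and then move it into any given open subset.
Since $t$ takes all values on $\Sigma\cap E_0$, we may thus assume that
$j(\Gamma\cap\Sigma)$ lies over~$I$.

Cut $E$ open along $\Sigma$ and define a diffeomorphism $\Psi$ of the
resulting manifold by
\[ \Psi(Z^s(\xi)):=X^s(j(\xi)),\qquad \xi\in\Sigma,\ 0\leq s\leq\ell.\]
We have $\Psi^*(\rmd t\wedge\rmd x)=\omega_*$, since both forms are closed, have
$Z$ in their kernel, and agree on~$\Sigma$. Hence $\Psi$ is an isomorphism from
$(E,\omega_*)$ to the manifold obtained from $(E,\rmd t\wedge\rmd x)$ by cutting
along $\Sigma$ and attaching the lower side to the upper side by the
area-preserving map
\[ k_{\Sigma}:=j\circ Z^{\ell}\circ j^{-1}\circ X^{-\ell}.\]
Both $\Psi$ and $k_{\Sigma}$ equal the identity outside
\[ \{|x|\leq 1,\ \rme^{-4\Lambda-\ell}\leq w\leq\rme^{-\Lambda+\ell}\},\]
which is a compact subset of the interior of~$Q^+$. In particular,
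$k_{\Sigma}$ is compactly supported in an open disc in~$\LL$. By the theorems of
Smale and Moser, it is generated by a Hamiltonian with compact support in this
disc. The core circle through $\xi\in\Gamma\cap\Sigma$ is mapped to the vertical
segment $X^{[0,\ell]}(j(\xi))$. This segment lies over~$I$, and its length is
bounded below independently of~$\xi$.

The same argument applies to $Q^-$, with $\theta=-t-\log|w|$ and
$X=-w\,\partial_w$. In this way we obtain finitely many disjoint discs in~$\LL$.
In terms of the parametrisation of $\LL$ by $\A\setminus\{x=0\}$ they lie in
$\{|x|>2\}$, where $D_{\tau}=D_{\sigma}$. Let $k$ be the product of the maps
$k_{\Sigma}$, read on the lower side of~$\LL$. The maps~$\Psi$, extended by the
identity, form the required isomorphism.
\end{proof}

\section{Realising small copies of a gluing map}
\label{section:small}
If the characteristics of an odd-symplectic form on $Q$ are transverse to the
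levels of~$z$ and tangent to $\{|x|=2\}$, we call the induced map from
$\{z=-6\}$ to $\{z=6\}$ its \emph{transit map}.

\begin{prop}
\label{prop:small}
Let $g=D_{\tau}\circ k$, with $k$ generated by a compactly supported
time-dependent Hamiltonian on~$\A$. Let $r\in\N$ and $\eta\in(0,\frac14)$.
For all sufficiently small $\delta>0$ there is an odd-symplectic form $\tom$
on $M$ such that
\begin{itemize}
\item[(i)] $\|\tom-\omega_*\|_{C^r}<\eta$;
\item[(ii)] $\tom=\omega_*$ outside the subset $\{|x|<\eta\}$ of~$Q$;
\item[(iii)] there is an isomorphism
$(M,\tom)\rightarrow(M_{g^{\delta}},\omega_{g^{\delta}})$ that equals the
identity on $M\setminus Q$.
\end{itemize}
\end{prop}

We may treat each component of $Q$ separately. After replacing $g$ by some
$g^{\delta_0}$ we have $g=D_{\tau_1}\circ k$, where $\tau_1$ is smooth and
equal to $\sigma$ outside $(-\frac12,\frac12)$, and the Hamiltonian of $k$ is
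supported in $\{|y|<\frac12\}$. Here we write $(t,y)$ for the coordinates
on~$\A$ before rescaling, so that $x=\delta y$.

\subsection{Approximation by sheared twists}
For a function $q$ on $\R/\ell\Z$ with mean value zero, set
$K_q(t,y):=(t,y+q(t))$. A \emph{sheared twist} is a map
\[ W(p,q):=K_q^{-1}\circ D_p\circ K_q.\]
In this subsection, $O(\eps^d)$ denotes a bound in every $C^r$-norm as
$\eps\rightarrow 0$, with a constant depending on~$r$. It is essential that the
exponents in (a) and (c) below do not depend on~$m$.

\begin{lem}
\label{lem:words}
Let $m\in\N$. For all small $\eps>0$ one can write
\[ k=W(p_L,q_L)\circ\cdots\circ W(p_1,q_1)\circ\hat{k},\]
such that, uniformly in~$j$,
\begin{itemize}
\item[(a)] $L\leq C\eps^{-2}$, with $C$ independent of $\eps$;
\item[(b)] $p_j$ is supported in $(-1,1)$, and $p_j=O(1)$;
\item[(c)] $|q_j|\leq\frac18$, and $\|q_j\|_{C^r}\leq C_r\eps^{-r}$ for
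all~$r$;
\item[(d)] $\hat{k}$ is supported in $\{|y|<1\}$, and $\hat{k}=\id+O(\eps^m)$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose first that $h=\id+V$ is an area-preserving diffeomorphism, depending
on~$\eps$, with support in $\{|y|\leq y_0\}$, $y_0\leq\frac34$, and with
$V=(V_1,V_2)=O(\eps^d)$ for some $d\geq 1$. Then
\[ \partial_tV_1+\partial_yV_2=-\det DV=O(\eps^{2d}).\]
Write $\overline{V}_i(y)$ for the mean value of $V_i$ over~$t$. It follows that
$\overline{V}_2=O(\eps^{2d})$. Let $G$ be the function with vanishing $t$-mean
and $\partial_tG=\overline{V}_2-V_2$, and put
$X_G:=(\partial_yG,-\partial_tG)$. Then
\[ V=(\overline{V}_1,0)+X_G+O(\eps^{2d}).\]
Expand $G=\sum_{n\geq 1}G_n(y)c_n(t)$, where the $c_n$ are the sine and cosine
functions on $\R/\ell\Z$, ordered by frequency. The $G_n$ are supported in
$[-y_0,y_0]$, and $G_n=O(\eps^dn^{-i})$ for every~$i$. In particular, the terms
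with $n>1/\eps$ contribute $O(\eps^{2d})$.

For $n\leq 1/\eps$ set $p:=\eps^{-d/2}G_n$ and $q:=\eps^{d/2}c_n$. The map
$W(p,q)\circ W(-p,0)$ sends $(t,y)$ to $(t_2,\,y+q(t_1)-q(t_2))$, where
\[ t_1=t-p(y),\qquad t_2=t_1+p(y+q(t_1)).\]
By Taylor's formula,
\[ W(p,q)\circ W(-p,0)=\id+(p'q,-pq')+O(\eps^{3d/2}n^{-2}).\]
Indeed, each term of the remainder has degree at least three in $p,q$ and their
derivatives. It contains at least one factor coming from~$p$, whose rapid decay
in $n$ absorbs the powers of $n$ produced by differentiating~$q$.
Observe that $(p'q,-pq')=X_{G_nc_n}$. The composition $\Omega$ of all these maps
with $W(\overline{V}_1,0)$ therefore equals $\id+V+O(\eps^{3d/2})$. Hence
$\Omega^{-1}\circ h=\id+O(\eps^{3d/2})$, with support in
$\{|y|\leq y_0+\eps^{1/2}\}$.

Now subdivide the Hamiltonian isotopy so that $k=k_n\circ\cdots\circ k_1$ with
$n=\lceil 1/\eps\rceil$ and $k_i=\id+O(\eps)$, uniformly in~$i$. Apply the
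preceding step to each $k_i$ a number of times that depends only on~$m$. This
gives $k_i=\Omega_i\circ h_i$, where $h_i=\id+O(\eps^{m+1})$ and $\Omega_i$ is a
product of at most $C/\eps$ sheared twists satisfying (b) and~(c). In particular,
$\Omega_i=\id+O(\eps)$. By the chain rule and the discrete Gronwall inequality,
the maps $\Phi_i:=\Omega_i\circ\cdots\circ\Omega_1$ and their inverses are
bounded in every $C^r$-norm. Thus
\[ \hat{k}:=\Phi_n^{-1}\circ k=(\Phi_{n-1}^{-1}h_n\Phi_{n-1})\circ\cdots\circ
(\Phi_1^{-1}h_2\Phi_1)\circ h_1\]
satisfies~(d).
\end{proof}

\subsection{The perturbation}
We construct the form $\tom$ of Proposition~\ref{prop:small} in five steps.
The construction uses Lemma~\ref{lem:words} and parameters
$\delta\ll\nu\ll 1$. The values of $\nu$, $\eps$ and $m$ will be fixed in
Section~\ref{subsection:estimates}. Let $\kappa$ be an even cut-off function,
non-increasing on $[0,\infty)$, supported in $[-2,2]$, and equal to $1$
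precisely on $[-1,1]$.

\emph{Step 1: Opening the plug.}
For $0<a<\eta/6$ set $\varphi_a(x):=(1-\kappa(x/a))\varphi(x)$. Define $H_a$ and
$\omega_a$ by the formulae for $H$ and $\omega_*$, with $\varphi_a$ in place
of~$\varphi$. Since $\varphi$ is flat at~$0$, we have
$\omega_a\rightarrow\omega_*$ in $C^{\infty}$ as $a\rightarrow 0$. We fix $a$
such that $\|\omega_a-\omega_*\|_{C^r}<\eta/2$, and put $\mu:=2\delta/a$.

Divide $[-\frac52,-2]$ into $4L+1$ intervals of equal length. Name every
second one, in increasing order, $I_1,J_1,\ldots,I_L,J_L$. Choose an even
function $\rho(z)\geq 0$, supported in $\{\frac12<|z|<\frac92\}$, with
$\|\rho\|_{C^{r+1}}\leq C\nu L^{r+1}$ and
\[ \mu\leq\rho\leq\nu\ \text{ for }1\leq|z|\leq 4,\qquad
\rho=\nu\ \text{ on each }I_j,\qquad
\rho=\mu\ \text{ on each }J_j\text{ and on }[\tfrac52,3].\]
Set
\[ \tH:=H_a+\rho(z)\,x\,\kappa(x/3a),\qquad
\omega_1:=\rmd t\wedge\rmd\tH+b\,\rmd x\wedge\rmd z.\]
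For small $\nu$ we have $\tH_x>0$ everywhere. Indeed, for $|x|\leq 3a$ this
derivative is the sum of $\partial_xH_a\geq 0$ and $\rho\geq 0$, which have no
common zero, and for $|x|\geq 3a$ the function $\partial_xH_a$ has a positive
lower bound.

For $|x|\leq a$ we have $\tH=(1-\zeta+\rho)x$, with slope at least~$\mu$.
So the region $\{|\tH|\leq 2\delta\}$ is contained in $\{|x|\leq a\}$. There the
characteristics of $\omega_1$ in $Q^-$ preserve $\tH$ and satisfy
\[ \frac{\rmd t}{\rmd z}=\frac{-\zeta}{1-\zeta+\rho}=:\gamma'(z),\]
where we normalise $\gamma(-6)=0$. Thus, on $\{|\tH|\leq 2\delta\}\subset Q^-$
the functions
\[ \bar{t}:=t-\gamma(z)\quad\text{and}\quad y:=\tH/\delta\]
are constant along the characteristics of~$\omega_1$.

\emph{Step 2: Inserting the shears.}
Let $\beta_j$ and $\hat{\beta}_j$ be bump functions with integral $1$, supported
in $I_j$ and $J_j$ respectively, with $C^i$-norms at most $C_iL^{i+1}$. Let $F_j$
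be the primitive of $q_j-q_{j-1}$ with mean value zero, where $q_0:=0$. Set
\[ F:=-\delta\,\kappa(2x/a)\sum_{j=1}^L\beta_j(z)\,F_j(t-\gamma(z)).\]
Define $\omega_2$ by adding $\rmd F\wedge\rmd z$ to $\omega_1$ on $Q^-$, and the
mirror image of this term under $z\mapsto-z$ on~$Q^+$.

For $z\in I_j$ and $|y|\leq 2$ we have $|x|\leq 2\delta/\nu\leq a/2$. There the
characteristics of $\omega_2$ satisfy
\[ \frac{\rmd\bar{t}}{\rmd z}=0,\qquad
\frac{\rmd y}{\rmd z}=\beta_j(z)\,(q_j-q_{j-1})(\bar{t}).\]
Let $\Pi_j$ be the map given by following these characteristics from the bottom
of $Q$ to the lower end of~$J_j$. Since $|q_i|\leq\frac18$ for all $i$, we find
\begin{equation}
\label{eqn:Pi}
\Pi_j=K_{q_j}\quad\text{on }\{|y|\leq\tfrac54\},
\text{ in the coordinates }(\bar{t},y).
\end{equation}
We need no information about $\Pi_j$ elsewhere, thanks to the mirror symmetry.
If $\Pi$ denotes the passage through all of~$Q^-$, then the passage through
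$Q^+$ is~$\Pi^{-1}$, since $\omega_2$ is invariant under $z\mapsto-z$.
The map $\Pi$ preserves $\{|x|\leq\frac14\}$, where $\tau=0$, and it is a twist
on the complement of this set. So the transit map of $\omega_2$ is
$\Pi^{-1}\circ D_{\tau}\circ\Pi=D_{\tau}$.

\emph{Step 3: Inserting the twists.}
Set
\[ \omega_3:=\omega_2+
\mu\sum_{j=1}^L\hat{\beta}_j(z)\,p_j(2x/a)\,\rmd x\wedge\rmd z,\]
with no mirror term this time. For $z\in J_j$ and $|x|\leq a$ we have
$\tH=\mu x$ and $y=2x/a$. So the new term adds $\hat{\beta}_j(z)p_j(y)$ to
$\rmd t/\rmd z$; that is, it inserts the twist $D_{p_j}$, in the coordinates
$(\bar{t},y)$, at the height~$J_j$. This twist is supported in $\{|y|<1\}$.
By (\ref{eqn:Pi}), its conjugate under $\Pi_j$ is $W_j:=W(p_j,q_j)$. Hence the
transit map of $\omega_3$ is
\[ D_{\tau}\circ(W_L\circ\cdots\circ W_1)^{\delta}.\]

\emph{Step 4: Adjusting the total twist.}
Set
\[ \omega_4:=\omega_3+
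\beta(z)\bigl(\tau_1(\tH/\delta)-\tau(\tH)\bigr)\tH_x\,\rmd x\wedge\rmd z.\]
For $z\geq\frac52$ all these forms are independent of $t$, and their
characteristics preserve~$\tH$. So the transit map of $\omega_4$ is
$(D_{\tau_1}\circ W_L\circ\cdots\circ W_1)^{\delta}$.

\emph{Step 5: Correcting the error.}
On the slab $\{-5\leq z\leq-\frac92\}$ we have $\omega_4=\rmd t\wedge\rmd x$.
Write $\hat{k}^{\delta}=\id+V$. The map $V$ is supported in $\{|x|<\delta\}$, and
\begin{equation}
\label{eqn:V}
\|V\|_{C^{r+1}}\leq C\eps^m\delta^{-r-1}.
\end{equation}
Let $\chi(z)$ be equal to $0$ near $-5$ and to $1$ near~$-\frac92$. If the bound
in (\ref{eqn:V}) is small, $(\xi,z)\mapsto(\xi+\chi(z)V(\xi),z)$ is a
diffeomorphism of the slab. Define $\tom$ on the slab as the push-forward of
$\rmd t\wedge\rmd x$ under this diffeomorphism, and $\tom:=\omega_4$ elsewhere.
Since $\hat{k}^{\delta}$ preserves area, $\tom$ is a smooth closed form.
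It restricts to an area form on each level of~$z$, and its transit map is
\[ (D_{\tau_1}\circ W_L\circ\cdots\circ W_1\circ\hat{k})^{\delta}=g^{\delta}.\]

\subsection{Proof of Proposition~\ref{prop:small}}
\label{subsection:estimates}
We compare $\tom$ with~$\omega_a$. The constants below may depend on
$a,r,m$ and~$g$, but not on $\delta,\eps,\nu$.

First consider the term added in Step~4. For $|x|\leq a$ its coefficient is
$\mu\,\beta(z)\,\tau_1(2x/a)$, whereas the $\beta$-term of $\omega_a$ vanishes.
For $|x|\geq a/2$ its coefficient is $\beta(z)(\sigma-\tau)(x)\tH_x$, which
differs from that of the $\beta$-term of $\omega_a$ by
$\mu\,\beta(z)(\sigma-\tau)(x)\,(x\kappa(x/3a))'$. So the difference of the two
$\beta$-terms is supported in $\{|x|\leq 6a\}$ and has $C^r$-norm at
most~$C\delta$. All other changes are supported in $\{|x|\leq 6a\}$ by
construction. This proves~(ii).

On the intervals $I_j$ we have $\gamma'=-1/\nu$. Adding the contributions of
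Steps 1 to~5, in this order, we obtain
\[ \|\tom-\omega_a\|_{C^r}\leq C\Bigl(\nu L^{r+1}
+\delta L^{r+2}(\eps\nu)^{-r-1}+\delta L^{r+1}+\delta
+\eps^m\delta^{-r-1}\Bigr).\]
Recall that $L\leq C\eps^{-2}$. Put
\[ n_0:=(2r+4)(r+2)+1,\qquad m:=n_0(r+2),\qquad
\eps:=\delta^{1/n_0},\qquad \nu:=\eps^{2r+3}.\]
Then $\delta/\nu\rightarrow 0$ as $\delta\rightarrow 0$, and each of the five
terms is at most~$C\eps$. This proves~(i) for small~$\delta$.

For (iii), note that $g^{\delta}=D_{\sigma}$ for $|x|\geq\delta$. So
$M_{g^{\delta}}$ is the union of $M\setminus Q$ and
$Q^-\cup_{g^{\delta}}Q^+$. Consider the characteristic of $\tom$ that enters $Q$
at $(\xi,-6)$. Send its point at height $z$ to $(\xi,z)\in Q^-$ if $z\leq 0$, and
to $(g^{\delta}(\xi),z)\in Q^+$ if $z\geq 0$. This defines a diffeomorphism
$Q\rightarrow Q^-\cup_{g^{\delta}}Q^+$ that pulls back $\rmd t\wedge\rmd x$
to~$\tom$. It equals the identity near $\partial Q$, because the transit map
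is~$g^{\delta}$ and $\tom=\rmd t\wedge\rmd x$ for $|x|\geq 1$ or $|z|\geq 5$.
\qed

\section{Proof of Theorem~\ref{thm:main}}
\label{section:proof}
Let $\calO$ be the set of all forms $c\,\Phi^*\omega_*$, where $c>0$ and $\Phi$
is a diffeomorphism of~$M$. Let $\overline{\calO}$ be its closure in the space
of odd-symplectic forms with the $C^{\infty}$-topology. That space is open in
the Fr\'echet space of closed $2$-forms, so $\overline{\calO}$ is a Baire space.
By Lemma~\ref{lem:core} it consists of exact forms. For a non-empty open set
$U\subset M$, let $\calO_U\subset\overline{\calO}$ be the set of forms all of
whose characteristics meet~$U$. Since $M$ is compact, $\calO_U$ is open.

\begin{lem}
\label{lem:dense}
The set $\calO_U$ is dense in $\overline{\calO}$.
\end{lem}

\begin{proof}
As $U$ is arbitrary, and $\calO$ is a single orbit under scalings and
diffeomorphisms, it suffices to approximate $\omega_*$ by forms in~$\calO_U$.

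There are a non-empty open set $U'\subset M\setminus Q\subset N$ and
$\eta\in(0,\frac14)$ such that every point of $U'$ is joined to $U$ by a segment
of a characteristic of $\omega_*$ that avoids $\{|x|<\eta\}\subset Q$. If $U$ is
not contained in~$Q$, take $U'=U\setminus Q$. Otherwise, choose $\eta$ and an
open subset of $U$ on which $|H|>\eta$, follow the characteristics backwards
until they have just left~$Q$, and use $|H|\leq|x|$. We are free to
decrease~$\eta$.

By (D2) there are an open interval $I\subset\R/(\log\lambda)\Z$ and $d_0>0$ such
that every vertical segment of length at least $d_0$ in a fibre over $I$
meets~$U'$. Take $g$ and $c$ from Proposition~\ref{prop:absorb}. Given~$r$,
choose $\delta$ as in Lemma~\ref{lem:scaling}, so small that $c/\delta\geq d_0$
and that Proposition~\ref{prop:small} provides a form~$\tom$. We then have
isomorphisms
\[ (M,\delta\omega_*)\longrightarrow(M_g,\delta\omega_g)\longrightarrow
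(M_{g^{\delta}},\omega_{g^{\delta}})\longrightarrow(M,\tom),\]
so $\tom\in\calO$. In $M_{g^{\delta}}$, the image of each core circle contains a
vertical segment of length at least $c/\delta$ over~$I$, and hence meets~$U'$.
The last isomorphism is the identity on~$U'$. By
Proposition~\ref{prop:small}\,(ii), the image of each core circle in $(M,\tom)$
therefore meets~$U$. By Lemma~\ref{lem:core}, the closure of any characteristic
of $\tom$ contains one of these images. Thus $\tom\in\calO_U$, and
$\|\tom-\omega_*\|_{C^r}<\eta$.
\end{proof}

Now let $U$ run through a countable basis of the topology of~$M$. By Baire's
theorem, the intersection of the sets $\calO_U$ is dense in~$\overline{\calO}$.
It consists of exact minimal odd-symplectic forms. In view of
Theorem~\ref{thm:Fried}, this proves Theorem~\ref{thm:main}. It also shows that
there are minimal forms arbitrarily $C^{\infty}$-close to~$\omega_*$.

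\section{On the examples as energy levels}
\label{section:levels}

\begin{proof}[Proof of Corollary~\ref{cor:level}]
The plane field given by $\ker\rmd v$ outside $Q$ and by
$\ker(\rmd w+w\,\rmd t)$ on $Q^{\pm}$ is continuous and cooriented.
Since $Q^-$ and $Q^+$ are glued along a leaf, it is tangent to a
$C^0$-foliation of $M$ with smooth leaves. This is not a foliation by spheres.
By the theorem of Bowden~\cite{bowd16} and Kazez--Roberts~\cite{karo17}, such a
plane field can be $C^0$-approximated by a positive contact structure $\xi_+$
and by a negative contact structure~$\xi_-$.

By (\ref{eqn:transverse}), we may assume that $\ker\omega_*$ is transverse
to~$\xi_{\pm}$. The same then holds for a minimal form $\omega$ close
to~$\omega_*$. Choose a $1$-form $\vartheta$ with $\vartheta\wedge\omega>0$.
For small $s_0>0$, the manifold $[-s_0,s_0]\times M$ with the symplectic form
$\omega+\rmd(s\vartheta)$ is a weak filling of $(M,\xi_+)\sqcup(-M,\xi_-)$.
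By Eliashberg~\cite{elia04}, each of its two boundary components can be closed
off with a symplectic cap. In the resulting closed symplectic manifold the
hypersurface $\{0\}\times M$ is separating, so it is a regular level of a smooth
function. The Hamiltonian orbits on this level are the characteristics
of~$\omega$.
\end{proof}

\begin{rem}
The helicity $\int_M\vartheta\wedge\rmd\vartheta$ of an exact form
$\rmd\vartheta$ depends continuously on that form and is quadratic under scaling.
The proof of Lemma~\ref{lem:dense} exhibits $\omega_*$ as a limit of forms
isomorphic to $\delta\omega_*$ with $\delta\rightarrow 0$. Hence all forms in
$\overline{\calO}$ have helicity zero, just as the horocycle flows do.
\end{rem}

\begin{thebibliography}{99}

\bibitem{bbmy26}
F.~B\'eguin, C.~Bonatti, B.~Ma and B.~Yu,
Construction of Anosov flows on fibered hyperbolic $3$-manifolds,
arXiv:2603.06105.

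\bibitem{bgh22}
P.~Berger, N.~Gourmelon and M.~Helfter,
Every diffeomorphism is a total renormalization of a close to identity map,
arXiv:2210.09064.

\bibitem{betu22}
P.~Berger and D.~Turaev,
Generators of groups of Hamiltonian maps,
arXiv:2210.14710.

\bibitem{bowd16}
J.~Bowden,
Approximating $C^0$-foliations by contact structures,
\emph{Geom. Funct. Anal.} \textbf{26} (2016), 1255--1296.

\bibitem{elia04}
Ya.~Eliashberg,
A few remarks about symplectic filling,
\emph{Geom. Topol.} \textbf{8} (2004), 277--293.

\bibitem{fahe77}
A.~Fathi and M.~Herman,
Existence de diff\'eomorphismes minimaux,
\emph{Ast\'erisque} \textbf{49} (1977), 37--59.

\bibitem{flp79}
A.~Fathi, F.~Laudenbach and V.~Po\'enaru,
Travaux de Thurston sur les surfaces,
\emph{Ast\'erisque} \textbf{66--67} (1979).

\bibitem{fiho23}
J.~W.~Fish and H.~Hofer,
Feral curves and minimal sets,
\emph{Ann. of Math. (2)} \textbf{197} (2023), 533--738.

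\bibitem{foha13}
P.~Foulon and B.~Hasselblatt,
Contact Anosov flows on hyperbolic $3$-manifolds,
\emph{Geom. Topol.} \textbf{17} (2013), 1225--1252.

\bibitem{frie83}
D.~Fried,
Transitive Anosov flows and pseudo-Anosov maps,
\emph{Topology} \textbf{22} (1983), 299--303.

\bibitem{geze17}
H.~Geiges and K.~Zehmisch,
Odd-symplectic forms via surgery and minimality in symplectic dynamics,
arXiv:1711.08322.

\bibitem{gmpr26}
\'A.~Gonz\'alez-Prieto, E.~Miranda, D.~Peralta-Salas and I.~Ramos,
A smooth counterexample to the Hamiltonian Seifert conjecture in dimension four,
arXiv:2612.39742.

\bibitem{good83}
S.~Goodman,
Dehn surgery on Anosov flows, in:
\emph{Geometric Dynamics}, Lecture Notes in Math. \textbf{1007},
Springer, Berlin (1983), 300--307.

\bibitem{herm98}
M.~Herman,
Some open problems in dynamical systems,
\emph{Doc. Math.}, Extra Vol. ICM 1998, II, 797--808.

\bibitem{karo17}
W.~H.~Kazez and R.~Roberts,
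$C^0$ approximations of foliations,
\emph{Geom. Topol.} \textbf{21} (2017), 3601--3657.

\bibitem{kupe96}
G.~Kuperberg,
A volume-preserving counterexample to the Seifert conjecture,
\emph{Comment. Math. Helv.} \textbf{71} (1996), 70--97.

\bibitem{plan72}
J.~F.~Plante,
Anosov flows,
\emph{Amer. J. Math.} \textbf{94} (1972), 729--754.

\bibitem{thur79}
W.~P.~Thurston,
\emph{The Geometry and Topology of Three-Manifolds},
lecture notes, Princeton University (1979).

\bibitem{wils66}
F.~W.~Wilson,
On the minimal sets of non-singular vector fields,
\emph{Ann. of Math. (2)} \textbf{84} (1966), 529--536.

\end{thebibliography}

\end{document}
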